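\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

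\begin{document}

\title{\textbf{On the branch points of min-max minimal surfaces in three-manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The min-max theory of Colding-Minicozzi and Zhou realizes the width of a class of genus $g$ sweep-outs by a bubble tree of branched minimal surfaces. We prove that in a closed three-manifold, with an arbitrary smooth metric, the sweep-outs can be chosen so that no limit of a min-max sequence has a true branch point. Hence the width is the area of a smooth minimal immersion of total genus at most $g$, and every slice of almost maximal area is close to such an immersion. This is the mountain pass counterpart of the Osserman-Gulliver theorem. In each dimension at least four we give an example in which no such choice of sweep-outs exists.
\end{abstract}

\section{Introduction}

\subsection{Background}

A minimal surface found as a conformal harmonic map may have branch points. For area minimizers in a three-manifold, Osserman \cite{O}, Alt \cite{Alt} and Gulliver \cite{G1} showed that there are no true interior branch points\footnote{A branch point is \emph{false} if some neighborhood of it is mapped into a smoothly embedded surface, and \emph{true} otherwise. A false branch point is a singularity of the parametrization only.}. Their proofs construct a competitor of smaller area, which gives no contradiction for a surface obtained by min-max.

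Colding and Minicozzi \cite{CM} developed a min-max theory for maps from the sphere. Zhou extended it to tori \cite{Z1} and to surfaces of genus $g\geq2$ \cite{Z2}. Later work has produced Morse index bounds (Sun \cite{Su}), a viscosity approach (Rivi\`ere \cite{Ri}, Pigati-Rivi\`ere \cite{PR}, Gaia-Li \cite{GL}), and existence theorems in high codimension from families with several parameters (Cheng-Zhou \cite{CZ}, Nguyen \cite{Ng}). For a given metric, all of these constructions yield branched surfaces. Moore \cite{Mo} and Nguyen \cite{Ng} study branch points for generic metrics. Such results do not pass to a given metric, because immersed minimal surfaces of index one can converge to a branched surface. The Simon-Smith theory \cite{CD} does give smooth surfaces in dimension three, but its width is defined by isotopies of embedded surfaces and is a different quantity.

Here we remove the branch points from the main theorem of \cite{Z2}, and from those of \cite{CM,Z1}, for every metric on a closed three-manifold.

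\subsection{Main result}

Let $\Sigma$ be a closed connected oriented surface of genus $g\geq0$, let $(N,h)$ be a closed smooth Riemannian manifold, and put $\M=C^0\cap W^{1,2}(\Sigma,N)$. A \emph{sweep-out} is a continuous path $\beta:[0,1]\to\M$ whose ends are mapped to points or curves and have zero area. The \emph{width} of its homotopy class is
$$\W=\inf_{\rho\in[\beta]}\ \max_{t\in[0,1]}\Area(\rho(t)).$$
We write $|u|$ for the varifold of a map $u$, and $d_V$ for the varifold distance.

\begin{theorem}\label{main}
Let $\dim N=3$ and $\W>0$. There are $\rho_n\in[\beta]$ with $\max_t\Area(\rho_n(t))\to\W$ and the following property. For each $\ep>0$ there are $n_1$ and $\delta>0$ such that, whenever $n>n_1$ and
$$\Area(\rho_n(t))>\W-\delta,$$
there is a smooth minimal immersion $u:\Sigma'\to N$, without any branch points, satisfying
$$\Area(u)=\W,\qquad d_V\big(|\rho_n(t)|,|u|\big)\leq\ep.$$
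Here $\Sigma'$ is a closed orientable surface, possibly disconnected, of total genus at most $g$.
\end{theorem}

In \cite{Z2} the corresponding $u$ is a conformal harmonic map with uncontrolled branch points. We make no assumption on the curvature or the topology of $N$. For $g=0$ the theorem says that the Colding-Minicozzi width of a three-manifold is a sum of areas of immersed minimal spheres.

\subsection{Further discussion}

Theorem \ref{main} follows from a statement about bubble tree convergence, which is recalled in \S\ref{notations}.

\begin{theorem}\label{main2}
Let $\dim N=3$ and $\W>0$. There are $\rho_n\in[\beta]$ with $\max_t\Area(\rho_n(t))\to\W$ such that every sequence $\rho_n(t_n)$ with area tending to $\W$ has a subsequence which bubble converges, with the energy identity, and the limit has no true branch points. That is, each non-constant component of the limit is a branched covering followed by a smooth minimal immersion.
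\end{theorem}

The assumption on the dimension cannot be dropped.

\begin{theorem}\label{example}
For every $k\geq4$ and $g\geq3$ there are a closed Riemannian $k$-manifold and a class $[\beta]$ with $\W>0$ such that the following holds. Every sequence $\rho_n\in[\beta]$ with $\max_t\Area(\rho_n(t))\to\W$ has slices of area tending to $\W$ which subconverge to a varifold that is not induced by a minimal immersion.
\end{theorem}

Theorem \ref{main2} does not exclude nodes, bubbles or multiple coverings, and it concerns families with one parameter only.

Two different mechanisms enter the proof. First, the area of any map near a true branch point can be lowered by a definite amount without first being raised appreciably. A mountain pass therefore cannot have two true branch points with different images. On the other hand, the total branching order of a closed surface in a three-manifold is even. Together with a transversality argument, this settles the case of generic metrics.

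Second, as generic metrics converge to $h$, a branch point of order two may form by the shrinking of an Enneper surface. This is the main difficulty. We show that if the limiting branch point is true, then the two descending directions of the Enneper saddle can be joined below its level, so that the saddle is not a mountain pass. The joining path lives at an intermediate scale. Its existence comes from the irreducibility of the generic fiber of an explicit polynomial on $\C^2$.

The paper is organized as follows. In \S\ref{sketch} we fix notation and collect the results we quote. In \S\ref{regularity} we prove a regularity theorem for almost minimizing sequences of maps. Generic metrics are treated in \S\ref{generic}, and the Enneper degeneration in \S\ref{compactness}. The three theorems are proved in \S\ref{convergence}.

\section{Sketch of the variational method}\label{sketch}

Until \S\ref{higher} we assume $\dim N=3$.

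\subsection{Some notations}\label{notations}

Varifolds are measures on the bundle of unoriented $2$-planes, and $d_V$ is the bounded Lipschitz distance. We often use metrics $h_j$ converging smoothly to $h$, and write $\Area_j$ for their area functionals. The varifolds of a map for $h_j$ and for $h$ differ by a factor which tends uniformly to $1$; we suppress this factor. All homotopies of paths that we construct fix the ends.

We fix $r_0>0$ so small that the following hold on geodesic balls of radius at most $10r_0$, for $h$ and all nearby metrics. The squared distance $\varrho^2$ from the center is strictly convex. The radial retractions onto concentric balls are $1$-Lipschitz. In normal coordinates, as quadratic forms,
\begin{equation}\label{slow}
s^2h(x+s\zeta)\leq s^2(2-s)h(x+\zeta)\leq h(x+\zeta),\qquad 0\leq s\leq1,
\end{equation}
whenever $x$ and $x+\zeta$ lie in the ball. All balls below are of this size.

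A sequence $u_n\in\M$ \emph{bubble converges} to $u:\Sigma^*\to N$ if the following hold. The Riemann surface $\Sigma^*$ is closed, possibly disconnected, and has total genus at most $g$.\footnote{It is the disjoint union of the compactified parts of the nodal surface in \cite{Z2} and of the bubble spheres.} The map $u$ is conformal and harmonic. There are embeddings $\phi_n$ into $\Sigma$ of domains which exhaust $\Sigma^*$ minus a finite set, with $u_n\circ\phi_n\to u$ in $W^{1,2}_{loc}$. Finally, there are conformal structures $\tau_n$ on $\Sigma$ such that $\phi_n^*\tau_n$ converges to the structure of $\Sigma^*$ and the Dirichlet energies satisfy $E(u_n,\tau_n)\to E(u)$. In this case $|u_n|\to|u|$, and we call $|u|$ a \emph{tree varifold}.

\begin{definition}
A varifold $V$ is \emph{regular} at a point if near that point it is a finite sum of smooth properly embedded minimal disks, called \emph{sheets}. Repetitions and the empty sum are allowed. The open set of such points is $\Reg V$. We call $V$ regular if $\Reg V=N$.
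\end{definition}

By unique continuation, the germs of the sheets form a minimal surface, properly immersed in $\Reg V$, on which the multiplicity is locally constant. Regularity is preserved under limits with bounds on the mass and on the second fundamental form $A$ of the sheets. Since a ball contains no closed minimal surface, we also have:
\begin{itemize}
\item[(U)] Two varifolds which are regular in an open set $O$, and agree in $O$ outside a closed ball contained in $O$, agree in $O$.
\end{itemize}

A \emph{simple surface} is a conformal harmonic map $\iota:S\to N$ of a closed surface, possibly disconnected or non-orientable, such that no two disjoint non-empty open sets have the same image. It is an embedding away from a closed set of measure zero, and all its branch points are true.

\subsection{Summary of known results}\label{known}

We use the monotonicity formula, the constancy theorem, and Allard's rectifiability and regularity theorems \cite{Al}, together with the following facts.

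\medskip
$\mathbf{1}^\circ$. The non-constant components of a conformal harmonic map of a closed surface factor, by conformal branched coverings, through a simple surface \cite{GOR,G2}. Thus a tree varifold is a sum of components of a simple surface with positive integer multiplicities. It fails to be regular exactly at the images of the branch points of that simple surface.

$\mathbf{2}^\circ$. At a branch point of order $m$, $\partial_z\iota$ is $z^m$ times a smooth non-vanishing section, so the tangent plane extends smoothly. At a true branch point of order two, the three sheets separate at a finite order \cite{MW}. Hence the order of contact of $\iota$ with smooth surfaces is bounded there. An area minimizing disk in a three-manifold has no true interior branch point \cite{O,G1,MW}.

$\mathbf{3}^\circ$. A stable immersed minimal surface, one- or two-sided, satisfies $|A|\leq C/\min(1,r)$, where $r$ is the intrinsic distance to its boundary \cite{Sc,Ro}. A complete connected orientable non-flat minimal immersion in $\R^3$ of index at most one is a catenoid or an Enneper surface \cite{LR}.

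$\mathbf{4}^\circ$. A smooth strictly convex function has no local maximum on the support of a stationary varifold \cite{W1}.

$\mathbf{5}^\circ$. (Courant's condition of cohesion \cite{Co,FW}.) Let $\Omega$ be a compact connected oriented surface with boundary. Let $v_i:(\Omega,\tau_i)\to\R^3$ be smooth maps of bounded energy whose boundary values parametrize fixed disjoint Jordan curves. Suppose that the images of all non-contractible loops have length bounded below by a positive constant. Then, after reparametrization and passing to a subsequence, $\tau_i$ converges smoothly, and $v_i$ converges weakly in $W^{1,2}$ and uniformly on $\partial\Omega$.

$\mathbf{6}^\circ$. (Similarity principle \cite{V}.) If $|\partial_{\bar z}f|\leq C|f|$ on a disk, then $f$ is $e^\psi$ times a holomorphic function, where $\psi$ is bounded in $C^{1/2}$ in terms of $C$ and the radius.

\medskip
We use the min-max theory of \cite{CM,Z1,Z2} in the following form; see also \cite{CZ}.

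\begin{theorem}[Colding-Minicozzi, Zhou]\label{tight}
Let $\gamma_n$ be paths in $\M$ with $\max_t\Area(\gamma_n(t))\to\ell$, whose ends have area at most some $\ell'<\ell$. Let $\eta_n>0$ tend to $0$. There are paths $\rho_n$ homotopic to $\gamma_n$ such that:
\begin{itemize}
\item[(a)] $\Area(\rho_n(t))\leq\Area(\gamma_n(t))+\eta_n$ for all $t$;
\item[(b)] if $\Area(\rho_n(t_n))\to\ell$ along a subsequence, then $d_V(|\rho_n(t_n)|,|\gamma_n(t_n)|)\to0$ along it, and a further subsequence of $\rho_n(t_n)$ bubble converges.
\end{itemize}
\end{theorem}

\begin{remark}
The cited papers apply their construction to a minimizing sequence of sweep-outs. Minimality serves there only to provide slices as in (b). We indicate how (a) and the distance estimate are read off.

The construction begins with a mollification and a change on a small disk, which move the varifolds as little as we wish. Next comes a reparametrization, which makes the energy as close to the area as we wish. Finally each slice undergoes at most two harmonic replacements. Each operation is joined to the identity by a homotopy obeying (a), so it can be switched off near the ends, as is done in \cite{CZ}.

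In (b), the energy lost in the replacements tends to zero. If $v$ replaces $u$ on the unit disk, this loss controls $\int|\nabla(u-v)|^2$ by \cite[Theorem 3.1]{CM}. It also controls $\int|u-v|^2|\nabla v|^2$, by the estimate $|\nabla v|\leq C/(1-|z|)$ and Hardy's inequality. These two integrals control $d_V(|u|,|v|)$.
\end{remark}

\subsection{Sketch of the proof}

There are three steps. \textbf{First}, we show that maps whose area cannot be lowered without crossing a barrier converge to a regular varifold (Theorem \ref{am}). \textbf{Second}, for generic metrics we single out the \emph{essential} varifolds, which are the true mountain passes. We show that they are regular (Proposition \ref{essential}), and that they remain so in the limit of metrics (Theorem \ref{limit}). \textbf{Finally}, we combine the two steps to obtain sweep-outs whose almost maximal slices all lie near a fixed compact set of regular varifolds, and we apply Theorem \ref{tight} to them.

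\section{Regularity for almost minimizing sequences of mappings}\label{regularity}

Let $h_j\to h$ smoothly, and let $O\subset N$ be open.

\begin{definition}
An \emph{$O$-deformation} is a path $u_s$ in $\M$ for which there is a compact $K\subset\Sigma$ with $u_s=u_0$ off $K$ and $u_s(K)\subset O$ for all $s$. A sequence $u_j$ is \emph{almost minimizing in $O$} if there are $L_j>\Area_j(u_j)$ and $\delta_j\to0$ such that every $O$-deformation of $u_j$ along which $\Area_j<L_j$ ends with $\Area_j\geq L_j-\delta_j$.
\end{definition}

\begin{theorem}\label{am}
If $u_j$ is almost minimizing in $O$ and $|u_j|\to V$, then $V$ is regular in $O$. If $B_{3r_0}(x)\subset O$, the sheets through $x$ satisfy $|A|(x)\leq C_0$, where $C_0$ depends only on $h$.
\end{theorem}

We follow the replacement scheme of Pitts \cite{P} and Simon-Smith \cite{CD}. Our deformations are homotopies and our sheets may cross, so the replacements have to be constructed and glued differently.

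\subsection{A constrained Plateau-Douglas problem}

\begin{lemma}\label{douglas}
Let $\Omega$ be a compact oriented surface, $r\leq2r_0$, and $u:\Omega\to B_{2r}$ a smooth map which embeds $\partial\Omega$ onto $\Gamma\subset B_r$. Given $L>\Area(u)$, let $\mathcal C$ be the set of maps joined to $u$ by a path in $C^0\cap W^{1,2}(\Omega,B_{2r})$ with fixed boundary values and area less than $L$. Then some limit of varifolds of maps in $\mathcal C$ is supported in $\overline B_r$, is regular off $\Gamma$, and satisfies $|A|\leq C/\dist(\cdot,\Gamma)$. The constant $C$ is uniform for metrics near $h$.
\end{lemma}

\begin{proof}
We work in normal coordinates. By approximation, maps and paths may be taken smooth. The components of $\Omega$ can be treated separately, after dividing $L-\Area(u)$ among them. A closed component can be contracted by dilations without increasing area, by \eqref{slow}. So let $\Omega$ be connected with boundary. We use induction on $-\chi(\Omega)$. Let $a=\inf_{\mathcal C}\Area$, and take smooth $v_i\in\mathcal C$ with area tending to $a$. By radial retraction we may assume that their images lie in $\overline B_{3r/2}$.

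\medskip
\textbf{Case 1: there are non-contractible loops whose images have length tending to zero.}
Along a subsequence, the image of such a loop lies in $\{|x-x_i|<\ep_i\}$, where $\ep_i\to0$ and the norm is that of $h(x_i)$. The preimage of this ball then contains a non-contractible simple closed curve in the interior of $\Omega$. For $0\leq\ep\leq\ep_i$, the maps
$$x\mapsto x_i+\big(1-\ep/|x-x_i|\big)_+(x-x_i)$$
move points by $O(\ep_i)$ and have Lipschitz constant $1+o(1)$ for $h$. To see the latter, consider $|x-x_i|\leq\sqrt{\ep_i}$ and its complement separately. Compose $v_i$ with these maps, and restore the boundary values by ruled strips of area $O(\ep_i)$. For large $i$ we obtain a map in $\mathcal C$ which is constant on a non-contractible annulus.

Cut $\Omega$ along this annulus and attach two disks, on which the map is extended by that constant. Each component of the new surface $\Omega'$ has larger Euler characteristic than $\Omega$. Any smooth deformation of the map on $\Omega'$ induces one on $\Omega$ with the same varifolds. Indeed, we map the two outer thirds of the annulus onto the disks, and the middle third onto the segment joining the images of their centers. The induction hypothesis finishes this case.

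\medskip
\textbf{Case 2: there are no such loops.}
This includes the case of the disk. Choose conformal structures with $E(v_i,\tau_i)\to a$, by adding a small metric to $v_i^*h$. By \S\ref{known}.$5^\circ$ we may assume that $\tau_i\to\tau$, and that $v_i\to v$ weakly in $W^{1,2}$, almost everywhere, and uniformly on $\partial\Omega$.

Choose smooth maps $v^i$ into $B_{7r/4}$ with $v^i\to v$ strongly in $W^{1,2}$ and almost everywhere, whose boundary values converge uniformly and have bounded length. For this, mollify the trace of $v$ and extend it harmonically, approximate the remainder in $W^{1,2}_0$, and retract. Put $\zeta_i=v_i-v^i$, so that $\zeta_i\rightharpoonup0$. Uniformly in $s\in[0,1]$,
$$E(v^i+s\zeta_i,\tau)=E(v,\tau)+\frac{s^2}{2}\int h(v^i+s\zeta_i)(\nabla\zeta_i,\nabla\zeta_i)+o(1)\leq E(v_i,\tau)+o(1),$$
by \eqref{slow}. The ruled strips between the boundary values of $v^i+s\zeta_i$ and those of $v_i$ have area $o(1)$. So for large $i$, the map $v^i$ with its strips attached is a reparametrization of an element of $\mathcal C$. Hence
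$$a\leq\Area(v)\leq E(v,\tau)\leq a.$$
Thus $v$ is weakly conformal, and $|v|$ is a limit of varifolds of maps in $\mathcal C$.

Let $\xi_s$ be a path in $C^0\cap W^{1,2}(\Omega,\R^3)$ with $\xi_0=0$, supported in the interior and uniformly small, such that $\Area(v+\xi_s)<L$. Using $v^i+\xi_s$ we get $\Area(v+\xi_1)\geq a$. In particular $v$ is weakly harmonic. It is therefore smooth inside and continuous up to the boundary \cite{HKW}, and it maps into $\overline B_r$ by the maximum principle. It is also stable.

Moreover $v$ minimizes area on every sufficiently small disk. Indeed, a competitor with less area can be retracted into a small ball. Dilations then join both the competitor and $v$ to the cone over their common boundary curve, through disks of area less than $L-a$. By \S\ref{known}.$2^\circ$, $v$ has no true interior branch point.

So, over $N\setminus\Gamma$, the map $v$ is a proper branched covering of the properly immersed surface formed by the oriented germs of its image. Test functions on that surface pull back to $\Omega$, so it is stable. Now apply \S\ref{known}.$3^\circ$.
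\end{proof}

\subsection{Replacements}

Fix $u_j$ and $L_j$ as in Theorem \ref{am}. Let $\A$ be the set of subsequential limits of $|v_j|$, where $v_j$ is the end of an $O$-deformation of $u_j$ with $\Area_j<L_j$. All elements of $\A$ have the same mass. They are stationary in $O$, since otherwise a fixed flow would decrease $\Area_j(v_j)$ monotonically by a definite amount.

Let $V\in\A$ and $B=B_r(x)$, with $r\leq r_0$ and $B_{3r}(x)\subset O$. Then $V$ has a \emph{replacement} in $B$. This is an element $V'\in\A$ which equals $V$ outside $\overline B$ and is regular in $B$, with
\begin{equation}\label{curv}
|A|\leq C/\dist(\cdot,\partial B).
\end{equation}
To construct it, make $v_j$ smooth near the preimage of $\overline B$. Let $\Omega$ be the preimage of a closed concentric ball, of radius $r+o(1)$, whose boundary is transverse to $v_j$. Perturb $v_j$ so that it embeds $\partial\Omega$. These changes can be made with $\Area_j<L_j$. Then apply Lemma \ref{douglas} and let $j\to\infty$.

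\begin{lemma}\label{cones}
Let $V\in\A$, $y_i\to y\in O$ and $s_i\to0$. Suppose that the dilations of $V$ by $1/s_i$ about $y_i$ converge to a varifold $T$ in $\R^3$ whose mass ratio about $0$ is constant. Then the weight $\|T\|$ is the measure of a finite sum of planes through $0$.
\end{lemma}

\begin{proof}
Let $x\neq0$. Replace $V$ in the balls which correspond to $B_{|x|/2}(x)$, dilate, and pass to a limit $T'$. It is stationary and regular near $x$. Its mass ratio about $0$ equals that of $T$ for small and for large radii, so it is constant by monotonicity. Hence both $\|T\|$ and $\|T'\|$ are invariant under dilations. They agree near $0$, so they agree everywhere. The sheets of $T'$ near $x$ are thus minimal and conical, and so they are pieces of planes through $0$.
\end{proof}

\begin{lemma}\label{glue}
Let $V\in\A$ and $x\in O$. For almost every admissible $r$, every replacement $V'$ of $V$ in $B=B_r(x)$ satisfies $\Reg V'\supset B\cup\Reg V$.
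\end{lemma}

\begin{proof}
The wedge estimate below is as in \cite{DR}, and the gluing is modelled on \cite{SS}. For almost every $r$, the sphere $\partial B$ is transverse to all sheets of $V$, and it meets the intersections of distinct sheets in a set of length zero. We show that $V'=V$ near each $y\in\partial B\cap\Reg V$.

Suppose first that $V=m|D|$ near $y$ for a single disk $D$ through $y$. Let $\psi$ be the signed distance to $D$, cut off outside a small neighborhood of $y$. For small $\ep$, the functions $\varrho^2\pm\ep\psi$ are strictly convex. Suppose that the maximum of one of them on $\spt V'\cap\overline B$ exceeded $r^2$. It would be attained where $\psi\neq0$. Near such a point $\spt V'\subset\overline B$, which contradicts \S\ref{known}.$4^\circ$. Hence, near $y$,
\begin{equation}\label{wedge}
\dist(\cdot,D)\leq C\dist(\cdot,\partial B)\quad\text{on }\spt V'\cap\overline B.
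\end{equation}
Let $y'\in D\cap\partial B$ be close to $y$, and put $P=T_{y'}D$. By Lemma \ref{cones}, the weight of a tangent cone of $V'$ at $y'$ is a sum of planes. It equals $mP$ in the exterior half-space, and \eqref{wedge} excludes the plane $T_{y'}\partial B$. So it is $mP$, and $V'$ has density $m$ at $y'$.

Now let $x_i\in\spt V'\cap B$ tend to $y'$. Let $y_i$ be a nearest point of $D\cap\partial B$, at distance $s_i$. The density is $m$ at both $y_i$ and $y'$. So, by monotonicity, every limit of the dilations by $1/s_i$ about $y_i$ has constant mass ratio $m$. By Lemma \ref{cones} its weight is $mP$. By \eqref{wedge} we have $\dist(x_i,\partial B)\geq cs_i$. Then \eqref{curv} shows that the tangent planes of all sheets at $x_i$ tend to $P$.

Choose coordinates near $y$ with $D=\{x_3=0\}$ and $B=\{x_1>0\}$. Over a small half-disk, the sheets of $V'$ in $B$ project by a proper local diffeomorphism. They are therefore finitely many graphs, whose heights and gradients tend to zero at $\{x_1=0\}$. Extended by zero, each is a $C^1$ weak solution of the minimal surface equation, so it vanishes by unique continuation. The constancy theorem gives $V'=m|D|$ near $y$.

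For general $y$, each sheet of $V$ through $y$ contains points of the kind just treated, arbitrarily close to $y$. By unique continuation inside $B$, we get $V'\geq V$ near $y$. There $V'-V$ is a stationary varifold supported in $\overline B$. By \S\ref{known}.$4^\circ$ its support does not contain $y$.
\end{proof}

\subsection{Proof of Theorem \ref{am}}

By Lemma \ref{glue}, we can make an element of $\A$ regular on any compact subset of $O$. We replace successively in finitely many small balls covering the subset, adjusting each radius slightly. Hass and Scott \cite{HS} use a similar procedure for minimizers.

Let $y\in\spt V\cap O$. Apply this procedure to $\partial B_r(y)$, with balls of radius about $r/4$. The new varifold equals $V$ near $y$ and has the same mass in $B_{2r}(y)$. By \S\ref{known}.$4^\circ$ its support meets $\partial B_r(y)$, where its density is at least one. Monotonicity gives $\|V\|(B_{2r}(y))\geq cr^2$. By Lemma \ref{cones}, the density of $V$ is therefore a positive integer on $\spt V\cap O$. By Allard's theorems, $V$ is integral in $O$ and its regular points are dense in $\spt V\cap O$.

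Now take concentric balls with $B_{5r}\subset O$. Choose $V^0\in\A$ which equals $V$ in $B_r$ and is regular on $\overline B_{4r}\setminus B_{2r}$. For $x\in B_r\cap\Reg V$, cover $\overline B_{2r}\setminus\Reg V^0$ by balls with closures in $B_{3r}\setminus\{x\}$, and replace in them. The result $V^x$ is regular in $B_{4r}$. It equals $V^0$ outside $\overline B_{3r}$, and it equals $V$ near $x$. By (U), $V^x=V^*$ does not depend on $x$.

Thus $V=V^*$ on $B_r\cap\Reg V$, and by density $\spt V\cap B_r\subset\spt V^*$. By the constancy theorem, $V$ is regular at every point of $B_r$ where $\spt V^*$ is an embedded surface. The remaining points of $\spt V^*\cap B_r$ have area zero. So $V=V^*$ in $B_r$, and $V$ is regular in $O$.

The same argument applies to every element of $\A$. By (U), $V$ coincides with its replacements, and \eqref{curv} gives the curvature bound. \qed

\section{Min-max surfaces for generic metrics}\label{generic}

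\subsection{Generic metrics}

\begin{proposition}\label{genprop}
Every smooth metric on $N$ is a smooth limit of metrics, which we call \emph{generic}, with the following properties.
\begin{itemize}
\item[(a)] There are only countably many simple surfaces, up to reparametrization.
\item[(b)] A simple surface which has a branch point has two branch points with different images.
\item[(c)] If a simple surface is immersed and unstable, there is a smooth vector field $Y$ on $N$ whose normal part is supported on one component and has negative second variation.
\end{itemize}
\end{proposition}

The proof is a dimension count in the spirit of B\"ohme-Tromba \cite{BT}, Moore \cite{Mo} and White \cite{W2}; see also \cite{Ng}. We give it in full, since we need a version which allows branch points.

A \emph{type} consists of a closed surface $S$, integers $m_1,\dots,m_b\geq0$, and a submanifold $Z\subset N^b$. A \emph{solution} of this type is a simple surface $\iota:S\to N$ with distinct marked points $p_1,\dots,p_b$, which include all the branch points, such that the branching order at $p_i$ is $m_i$ and $(\iota(p_i))_i\in Z$. Put
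$$I=\dim Z-\sum_i(2m_i+1).$$
Let $\mathcal B$ be a separable Banach space which is continuously and densely included in $C^\infty(N)$.

\begin{lemma}\label{count}
Fix a type with $I\leq0$. For $\varphi$ in a residual subset of $\mathcal B$, the metric $e^{2\varphi}h$ has no solution of this type if $I<0$, and countably many up to reparametrization if $I=0$.
\end{lemma}

\begin{proof}
By second countability it suffices to work near one solution. On each component mark three more immersed points, and require their images to lie on fixed curves transverse to the surface. This does not change $I$, and nearby solutions acquire such marks in a unique way. After reparametrization the marked points are fixed, and the conformal structure $\tau$ lies in a finite dimensional Teichm\"uller slice for the marked surface.

The solutions are then zeros of a smooth map $\Phi(\varphi,\iota,\tau)$, with $\iota$ in a Sobolev space $H^k$ of high order. Its components are the tension field, the trace-free part of the pulled back metric, the derivatives of $\iota$ at $p_i$ of orders $1,\dots,m_i$, and equations for $Z$. The linearized tension field is elliptic. So $D_{(\iota,\tau)}\Phi$ has closed image and a finite dimensional kernel $K$. We claim that
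\begin{equation}\label{rank}
D_\varphi\Phi\ \text{ has rank at least }\dim K-I\ \text{ modulo the image of }D_{(\iota,\tau)}\Phi .
\end{equation}
Given this, perform the Lyapunov-Schmidt reduction to $\mathcal B\times K$, and keep $\dim K-I$ of the reduced equations with independent differentials. They define a submanifold which contains the zeros of $\Phi$. Its projection to $\mathcal B$ is Fredholm of index $I$, so the Sard-Smale theorem proves the lemma.

Let $J$ be the Jacobi operator multiplied by the conformal factor of $\iota$. By \S\ref{known}.$2^\circ$ it is a Laplacian plus a smooth potential, acting on the normal line bundle over all of $S$. For a normal section $f\in H^k$ and $a=(a_i)\in TZ$, set
$$\mathcal L(f,a)=\Big(Jf,\ \big(\partial_z^l(f-a_i^\perp)(p_i)\big)_{i,\ 0\leq l\leq m_i}\Big).$$
Here $a_i$ is extended as a constant field in a chart, and normal sections are written as functions using a local unit normal. There are $2m_i+1$ real conditions at $p_i$, so $\mathcal L$ has index $I$. If $(\dot\varphi,\dot\iota,\dot\tau)\in\ker D\Phi$, then the mean curvature vanishes to first order, and $\dot\iota-\dot\iota(p_i)=O(|z|^{m_i+1})$. Hence
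\begin{equation}\label{lin}
\mathcal L\big(\dot\iota^\perp,(\dot\iota(p_i))_i\big)=\big(|d\iota|^2(\nabla\dot\varphi)^\perp,0\big).
\end{equation}

Taking $\dot\varphi=0$ gives a map $K\to\ker\mathcal L$. It is injective. Indeed, an element of its kernel has $\dot\iota=d\iota(X)$, with $X=O(|z|)$ at each marked point and $\dot\tau=L_X\tau$ elsewhere. So $X$ extends smoothly and vanishes at the marked points. The slice is transverse to such variations, so $\dot\tau=0$. Then $X$ is conformal with three zeros on each component, and $X=0$. Therefore $\dim\operatorname{coker}\mathcal L\geq\dim K-I$.

Since $\iota$ is simple, $(\nabla\dot\varphi)^\perp$ can be any section supported in a suitable open subset of each component. Suppose that a functional annihilates the image of $\mathcal L$ and all the resulting right hand sides in \eqref{lin}. Its first component is a distribution $\eta$ with $J\eta=0$ off the marked points. By unique continuation, $\eta$ is supported at those points. There $J\eta$ is a combination of the derivatives $\partial_z^l$ and $\partial_{\bar z}^l$ of a Dirac mass, so its top order symbol is a harmonic polynomial. If $\eta\neq0$, that symbol is also a non-zero multiple of $|\xi|^2$, which is impossible. So $\eta=0$, and then the whole functional vanishes. Thus the right hand sides span $\operatorname{coker}\mathcal L$. Together with \eqref{lin} and the density of $\mathcal B$, this proves \eqref{rank}.
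\end{proof}

\begin{proof}[Proof of Proposition \ref{genprop}]
We apply Lemma \ref{count} to countably many types. If we mark just the branch points and take $Z=N^b$, then $I=\sum(2-2m_i)$. So all branch points have order one, and (a) holds. Requiring two of them to have the same image gives $I<0$. Marking in addition three immersed points with a common image gives $I=0$, so there are only countably many triple points.

For (b) it remains to show that the total branching order $b$ of a connected $S$ is even. Write $\iota^*TN=T\oplus\nu$, where $T$ is the extended tangent plane bundle. Put $a=w_1(S)=w_1(T)$ and $x=\iota^*w_1(N)$. Modulo $2$, the Euler number of $T$ is $\chi(S)+b$, and $a^2=\chi(S)$. By Wu's formulas, $w_2(N)=w_1(N)^2$, and $x^2=ax$ on $S$. Hence
$$ax=\iota^*w_2(N)=w_2(T)+a(a+x).$$
So $w_2(T)=a^2$, and $b$ is even.

For (c), the tangencies between distinct minimal sheets are isolated. The points of $S$ lying over tangencies or triple points thus form a countable compact set, which has zero capacity. So there is an unstable normal section, supported on one component, which vanishes near this set. It extends locally to an ambient field, also along transverse double curves, since the two normals are independent there. A partition of unity gives $Y$.
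\end{proof}

\subsection{Essential varifolds}

In this subsection the metric is generic.

\begin{definition}
A tree varifold $V$ of mass $\ell$ is \emph{essential} if there are paths $\alpha_n:[0,1]\to\M$ such that:
\begin{itemize}
\item $|\alpha_n(t)|\to V$ uniformly in $t$, and $\alpha_n(1)$ bubble converges;
\item the ends of $\alpha_n$ have area less than $\ell$, but $\alpha_n$ is not homotopic to a path with area less than $\ell$.
\end{itemize}
\end{definition}

\begin{lemma}\label{carrier}
Let $\Pi$ be a non-empty family of paths in $\M$ which is closed under homotopy, and put $\ell=\inf_{\gamma\in\Pi}\max_t\Area(\gamma(t))$. Suppose that all ends have area at most some $\ell'<\ell$. Let $U$ be a neighborhood of the closure of the set of essential varifolds of mass $\ell$. Then there is $\gamma\in\Pi$ such that $|\gamma(t)|\in U$ whenever $\Area(\gamma(t))\geq\ell$.
\end{lemma}

\begin{proof}
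Call a compact set of tree varifolds of mass $\ell$ a \emph{carrier} if the conclusion holds for each of its neighborhoods. Theorem \ref{tight} provides a carrier, namely the set of limits of slices of $\rho_n$ with area tending to $\ell$. The empty set is not a carrier, and the intersection of a chain of carriers is a carrier. So there is a minimal carrier $\mathcal K$. By Proposition \ref{genprop}(a) it is countable, so its isolated points are dense in it. It suffices to show that each isolated point $V$ is essential.

Choose $\gamma_n\in\Pi$ whose slices of area at least $\ell$ are at distance less than $1/n$ from $\mathcal K$. By compactness of $[0,1]$, the same holds for its slices of area at least $\ell-2\eta_n$, for suitable $\eta_n\to0$. Apply Theorem \ref{tight}. The slices of $\rho_n$ with area at least $\ell-\eta_n$ approach $\mathcal K$ uniformly.

Consider the finitely many components of $\{t:\Area(\rho_n(t))>\ell-\eta_n\}$ on which the area reaches $\ell$. For large $n$, each of these arcs is uniformly close either to $V$ or to $\mathcal K\setminus\{V\}$. If, for infinitely many $n$, all the arcs close to $V$ could be homotoped below $\ell$, then $\mathcal K\setminus\{V\}$ would be a carrier. So for large $n$ one such arc cannot. Its final point bubble converges along a subsequence, by Theorem \ref{tight}(b).
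\end{proof}

Let $V$ be a regular tree varifold of mass $\ell$, with underlying simple surface $S$. Let $\tilde\iota:\tilde S\to N$ be obtained by replacing each non-orientable component of $S$ by its orientation cover. The non-constant components of any bubble tree with varifold $V$ factor as $\tilde\iota\circ\pi$. We weight each component of $\tilde S$ by the total degree of $\pi$ over it; these weights are determined by $V$. For a smooth vector field $\xi$ along $\tilde\iota$, let $\mathbf A(\xi)$ be the weighted area of $\exp_{\tilde\iota}\xi$. Thus $\mathbf A(0)=\ell$.

\begin{definition}
Let $\xi$ have negative second variation. A \emph{bypass} for $\xi$ is a path in $\{\mathbf A<\ell\}$, continuous in $C^1$, which joins $-s\xi$ to $s\xi$ for small $s>0$.
\end{definition}

The component of $\{\mathbf A<\ell\}$ which contains $s\xi$ for all small $s>0$ is a locally constant function of $\xi$ on the cone of negative directions. This cone is connected if the index of $\tilde S$ is at least two. If the index is one, the cone has two components, exchanged by $\xi\mapsto-\xi$. So either every negative direction has a bypass or none does, and the first alternative holds if the index is at least two.

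\begin{proposition}\label{essential}
An essential varifold $V$ is regular. Moreover, either $S$ is stable, or $\tilde S$ has index one and has no bypass.
\end{proposition}

\begin{proof}
\textbf{Step 1: regularity.}
This is the one-parameter combinatorial argument of Almgren and Pitts \cite{P,CD}. Suppose that $V$ is not regular. By Proposition \ref{genprop}(b), it is not regular in either of two disjoint coordinate balls $O_1,O_2$. By Theorem \ref{am} there are $\delta>0$ and a neighborhood $U$ of $V$ with the following property. For $|u|\in U$, $i\in\{1,2\}$ and $\eta>0$, there is an $O_i$-deformation of $u$ which never raises the area by $\eta$, and finally lowers it by at least $\delta$.

Take $n$ so large that $\alpha=\alpha_n$ lies in $U$ and has area less than $\ell+\delta/2$. Let $4\eta$ be smaller than $\delta/2$, and smaller than the gaps between $\ell$ and the areas of the ends. Extend $\alpha$ by constants beyond $[0,1]$.

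In coordinates, an $O_i$-deformation of $\alpha(t)$ has the form $\alpha(t)+\xi_s$. For $t'$ near $t$, the path $\alpha(t')+\xi_s$ is again an $O_i$-deformation, and its area changes are the same up to an error $\eta$. Divide $[0,1]$ into short consecutive intervals. Attach such a deformation to each, using $O_1$ and $O_2$ alternately. Switch it on just before its interval, and off just after. At most two deformations are active at a time, and they have disjoint supports in $\Sigma$. So the area never increases by more than $4\eta$, and on $[0,1]$ it decreases by at least $\delta-4\eta$. The new path has area less than $\ell$, a contradiction.

\medskip
\textbf{Step 2: there is no bypass.}
Suppose that $S$ is unstable, and take $Y$ from Proposition \ref{genprop}(c). Assume that $Y\circ\tilde\iota$ has a bypass; we derive a contradiction. Put $F_s(x)=\exp_x(sY(x))$. As in \cite{MN}, there are small $s_0,c>0$ such that, for $|u|$ near $V$, the function $s\mapsto\Area(F_s\circ u)$ is concave on $[-s_0,s_0]$ and is at most $\ell-c$ at $\pm s_0$.

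By concavity, we can move from $\alpha_n(0)$ to one of the maps $F_{\pm s_0}\circ\alpha_n(0)$ without increasing area. The same holds for $u_n=\alpha_n(1)$. Both paths $F_{\pm s_0}\circ\alpha_n$ have area less than $\ell$. It therefore suffices to join $F_{-s_0}\circ u_n$ to $F_{s_0}\circ u_n$ with area less than $\ell$, by a path homotopic to $s\mapsto F_s\circ u_n$.

Write the bypass as $\theta s_0Y\circ\tilde\iota+\xi_\theta$, where $\theta\in[-1,1]$ and $\xi_{\pm1}=0$. Embed $N$ isometrically in a Euclidean space, and let $P_x$ be the orthogonal projection onto $T_xN$. Let $\chi$ be a cutoff function on the non-constant components of $\Sigma^*$ which vanishes near the finite exceptional set. Consider
$$u_{n,\theta}=\exp_{u_n}\Big(\theta s_0Y(u_n)+P_{u_n}\big[(\chi\cdot\xi_\theta\circ\pi)\circ\phi_n^{-1}\big]\Big),$$
where the last term is extended by zero. This path has the required ends and homotopy class.

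On compact subsets of the punctured $\Sigma^*$, the maps $u_{n,\theta}\circ\phi_n$ converge in $W^{1,2}$, uniformly in $\theta$. Off the image of a large compact set we have $u_{n,\theta}=F_{\theta s_0}\circ u_n$, which has small area there by the energy identity. So $\Area(u_{n,\theta})$ converges uniformly to the area of
$$\exp_{\tilde\iota\circ\pi}\big(\theta s_0Y\circ\tilde\iota\circ\pi+\chi\cdot\xi_\theta\circ\pi\big).$$
Take $\chi$ to be a logarithmic cutoff close to $1$ in $W^{1,2}$. Then this area is uniformly close to $\mathbf A(\theta s_0Y\circ\tilde\iota+\xi_\theta)$, which is less than $\ell$. This is the contradiction.
\end{proof}

\section{Compactness for essential varifolds}\label{compactness}

\begin{theorem}\label{limit}
Let $h_j\to h$ be generic metrics, and let $V_j$ be essential for $h_j$. If $V_j\to V$, then $V$ is regular.
\end{theorem}

The main ingredient is the following local statement.

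\begin{proposition}\label{enneper}
Let $h_j\to h$ smoothly. Let $\iota_j$ be $h_j$-conformal harmonic immersions of a disk, converging smoothly to a map $\iota$ which has a true branch point of order two at $0$. Then for infinitely many $j$, the immersion $\iota_j$ has a negative direction and a bypass for it, both compactly supported in the disk.
\end{proposition}

We first study a linear model, in which the branch point of $z^3$ is split into two by changing $z^3$ to a general cubic. Variations which move branch points also underlie Tromba's treatment of minimizers \cite{T}, and \eqref{rauch} below is a version of Rauch's variational formula. What we need in addition is that the set of variations which lower the energy is connected.

\subsection{The linear model}

For $c=(c_1,c_0)\in\C^2$ put $P_c(\zeta)=\zeta^3+c_1\zeta+c_0$. Near infinity, let $\psi_c=P_c^{1/3}=\zeta+O(1/\zeta)$. For a polynomial $Q$, write
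$$Q\circ\psi_c=\sum_kq_k\zeta^k=Q_++Q_-,$$
where $Q_+$ collects the terms with $k\geq0$. Let $\Res$ denote the coefficient of $\zeta^{-1}$, and define
$$F_Q(c)=\Res(Q_+'Q_-)=\sum_{k>0}kq_kq_{-k}.$$
This is a polynomial in $c$. For example,
\begin{equation}\label{F2}
F_{z^2}(c)=-\tfrac29c_1^2.
\end{equation}
Let $\chi$ be a fixed smooth function of $|\zeta|/R$, equal to $0$ for $|\zeta|\leq R$ and to $1$ for $|\zeta|\geq2R$. Put $D_R=\{|\zeta|\leq2R\}$ and
$$g_c=\zeta+\chi\cdot(\psi_c-\zeta),\qquad H_{Q,c}=\re(Q_++\chi Q_-).$$
For bounded $c$ and large $R$, the map $g_c$ is a diffeomorphism of $\C$.

\begin{lemma}\label{energy}
Uniformly for bounded $c$, and for $Q$ with bounded degree and coefficients,
$$\int_{D_R}|\nabla H_{Q,c}|^2-\int_{g_c(D_R)}|\nabla\re Q|^2=2\pi\re F_Q(c)+O(|c|^2R^{-2}).$$
\end{lemma}

\begin{proof}
Let $\Psi=Q_++\chi Q_-$. Then
$$|\nabla\re\Psi|^2=\Jac\Psi+2|\Psi_{\bar\zeta}|^2+2\re(\Psi_\zeta\Psi_{\bar\zeta}).$$
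Since $\Psi=Q\circ g_c$ on $\partial D_R$, Stokes' theorem gives $\int_{D_R}\Jac\Psi=\int_{g_c(D_R)}|Q'|^2$. We have $\Psi_{\bar\zeta}=\chi_{\bar\zeta}Q_-$, and
$$\int_{D_R}Q_+'\chi_{\bar\zeta}Q_-=\frac1{2i}\oint_{\partial D_R}Q_+'Q_-\,d\zeta=\pi F_Q(c).$$
The remaining terms are quadratic in $\nabla(\chi Q_-)$, and $Q_-=O(|c|/|\zeta|)$.
\end{proof}

\begin{lemma}\label{connected}
If $Q$ has degree $d\geq4$ and $3\nmid d$, then $\{\re F_Q<0\}\subset\C^2$ is connected.
\end{lemma}

\begin{proof}
Give $c_1$ and $c_0$ the weights $2$ and $3$. The part of $F_Q$ of highest possible weight $2d$ is a non-zero multiple of $F=F_{z^d}$. We first show that $F$ is not a constant times a proper power.

Take $Q=z^d$. A variation $\dot P$ of $P=P_c$ changes $Q\circ\psi_c$ by $(Q_+'+Q_-')\dot P/P'$. Integrating by parts in the residue gives
\begin{equation}\label{rauch}
\dot F=\Res\frac{\dot P\,\big((Q_+')^2-(Q_-')^2\big)}{P'}=\Res\frac{\dot P\,(Q_+')^2}{P'}.
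\end{equation}
Write $f=P^{d/3-1}=\sum f_k\zeta^k=f_++f_-$. Then $Q_+'=\frac d3P'f_++d(f_{-1}\zeta+f_{-2})$, so
\begin{equation}\label{partials}
\frac{\partial F}{\partial c_0}=\frac{2d^2}3f_{-1}f_{-2},\qquad
\frac{\partial F}{\partial c_1}=\frac{d^2}9\big(3f_{-2}^2-c_1f_{-1}^2\big).
\end{equation}
The coefficients $f_{-1}$ and $f_{-2}$ are the parts of weight $d-2$ and $d-1$ in the binomial series of $(1+c_1+c_0)^{d/3-1}$. Both weights are at least $2$, and the exponent is not an integer. So both are non-zero polynomials, and $F$ depends on $c_0$.

At a critical point of $F$ with $c_1\neq0$, \eqref{partials} gives $f_{-1}=f_{-2}=0$. Now $f$ solves $Pf'=(\frac d3-1)P'f$, and $f_-=O(\zeta^{-3})$. Hence the polynomial $Pf_+'-(\frac d3-1)P'f_+$ is $O(1/\zeta)$, so it vanishes. Thus $f=f_+$, and $P^{d-3}$ is the cube of a polynomial. Since $3\nmid d$, $P$ is a cube, which contradicts $c_1\neq0$. So all critical points of $F$ lie in $\{c_1=0\}$.

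If $F$ were a constant times a proper power, all its zeros would be critical. Then $F$ would be a multiple of a power of $c_1$, although it depends on $c_0$.

It follows that $F_Q$ is not of the form $p\circ G$ with polynomials $p$, $G$ and $\deg p\geq2$. By the Bertini-Krull theorem \cite{Sch}, $F_Q-a$ is then irreducible for all but finitely many $a\in\C$. So all but finitely many fibers of the open surjection $F_Q:\C^2\to\C$ are connected. If $\{\re F_Q<0\}$ were the disjoint union of two non-empty open sets, their images would be open sets which cover the half-plane and have finite, hence empty, intersection. This is impossible.
\end{proof}

For $Q=z^2$ the set in question has two components, by \eqref{F2}. They are the two sides of the Enneper saddle.

\subsection{A normal form near the branch point}

Put $q=\iota(0)$. In the next lemma, $o(\cdot)$ refers to $j\to\infty$ and $z\to0$.

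\begin{lemma}\label{normal}
In the setting of Proposition \ref{enneper}, we may pass to a subsequence, multiply the metrics by a constant, and make affine changes of $z$, so that the following holds. There are charts $(w,y)\in\C\times\R$ centered at $\iota_j(0)$, which converge smoothly to a chart orthonormal at $q$. There are also numbers $\la_j>0$ tending to $0$, and polynomials $Q_j$ of a fixed degree $n_0\geq4$, such that:
\begin{itemize}
\item[(a)] the level sets of $y$ are $h_j$-minimal;
\item[(b)] $\partial_z\big((w,\bar w,y)\circ\iota_j\big)=(3z^2,-3\la_j^2,3\la_jz)+o(|z|^2+\la_j^2)$;
\item[(c)] $2\partial_z(y\circ\iota_j)=(1+o(1))Q_j'(z)$, all zeros of $Q_j'$ tend to $0$, and $Q_j$ has no term of degree divisible by $3$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{Step 1: minimal foliations.}
Take a minimal disk tangent to $\iota$ at $q$. Choose coordinates $(w,y)$, orthonormal at $q$, in which the disk is $\{y=0\}$ and $\iota=(z^3,0)+O(|z|^4)$. After a dilation, $h$ is as close to the Euclidean metric as we wish.

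Fix $l$. For $h'$ near $h$ and small $(b,p)\in\R\times\C^l$, the implicit function theorem gives an $h'$-minimal graph over the unit disk with boundary values $b+\re\sum_{i=1}^lp_iw^i$. As $b$ varies, these graphs foliate a neighborhood of $q$. So $b$ defines a function $y_{p,h'}$ with minimal level sets.

For $h'=h$, let $y=\varphi_p(w)$ be the leaf through $q$. The map $p\mapsto(2\partial_w^i\varphi_p(0)/i!)_i$ fixes $0$ and is $C^1$-close to the identity near $0$. We relabel the foliations so that this map is the identity, on a ball whose size does not depend on the dilation. The function $\varphi_p$ is a difference of two solutions of the minimal surface equation, so its first non-zero Taylor term is harmonic. Thus, if $p_i$ is the first non-zero entry of $p$,
\begin{equation}\label{leaf}
\varphi_p(w)=\re(p_iw^i)+O(|w|^{i+1}).
\end{equation}

Let $y'$ be a function with minimal level sets and $dy'\neq0$. The trace of its Hessian on a plane $T$ vanishes when $T=\ker dy'$, so it is at most $C|dy'|_T|$ in absolute value. For a conformal harmonic map $v$ this gives
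$$|\Delta(y'\circ v)|\leq C|dv|\,|\nabla(y'\circ v)|.$$
So the similarity principle applies to $\partial_z(y'\circ v)$.

By \S\ref{known}.$2^\circ$ we may choose the minimal disk to have the largest possible order of contact $n_0$ with $\iota$. Then $n_0\geq4$, and $y\circ\iota=\re(\kappa z^{n_0})+o(|z|^{n_0})$ with $\kappa\neq0$. If $n_0=3i$, then $i\geq2$, and a dilation makes $\kappa$ small. By \eqref{leaf}, the leaf with $l=i$ and $p=(0,\dots,0,\kappa)$ would have higher contact. So $3\nmid n_0$. We now fix $l=\lfloor n_0/3\rfloor$ and the dilation.

\medskip
\textbf{Step 2: proof of (b).}
The section $\partial_z\iota_j$ of $\iota_j^*TN\otimes\C$ is holomorphic and isotropic. On a small disk, choose smoothly convergent holomorphic frames in which the complexified metric is $X_1X_2+X_3^2$. We arrange that the limit frame at $0$ is the coordinate frame. Since $\partial_z\iota_j$ has no zeros, it can be written in these frames as
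$$(3a_j^2,-3b_j^2,3a_jb_j),$$
with $a_j$ and $b_j$ holomorphic and without common zeros. Along a subsequence, $a_j\to z+O(z^2)$ and $b_j\to O(z^2)$. Translate $z$ so that $a_j(0)=0$, and put $\la_j=|b_j(0)|>0$. After passing to a subsequence and making a fixed rotation of $z$ and $w$, we have $b_j(0)/\la_j\to1$. Then $a_j=z+o(|z|)$ and $b_j=\la_j+o(|z|+\la_j)$. This gives (b) in any convergent sequence of charts whose limit agrees with $(w,y)$ to first order at $q$.

\medskip
\textbf{Step 3: choice of the foliation.}
Allow $j=\infty$, with $\iota_\infty=\iota$ and $h_\infty=h$. For small $p$ and large $j$, the similarity principle and the argument principle give, on a fixed small disk,
$$\partial_z(y_{p,h_j}\circ\iota_j)=U_{p,j}W_{p,j}.$$
Here $W_{p,j}$ is a monic polynomial of degree $n_0-1$ with all its zeros in the disk, and $U_{p,j}$ is continuous and has no zeros. By the $C^{1/2}$ bound, both depend continuously on $(p,j)$. Also $W_{0,\infty}=z^{n_0-1}$. Put $\kappa_0=U_{0,\infty}(0)$. Let $\Theta_j(p)\in\C^l$ list the coefficients of $z^{3i-1}$ in $W_{p,j}$, for $1\leq i\leq l$.

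Let $p\neq0$ be small, with first non-zero entry $p_i$. Since $3i<n_0$, \eqref{leaf} shows that the $i$-th entry of $\Theta_\infty(p)$ is a negative multiple of $p_i/U_{p,\infty}(0)$. Hence the linear homotopy from $-\kappa_0\Theta_\infty$ to the identity has no zero on small spheres. By degree theory, $\Theta_j$ has a zero $p^j$, with $p^j\to0$.

We take $y_{p^j,h_j}$ as the vertical coordinate, multiply it by a fixed positive constant to normalize it, and center the chart at $\iota_j(0)$. Then (a) and (c) hold, with $Q_j(0)=0$ and $Q_j'$ a fixed multiple of $W_{p^j,j}$.
\end{proof}

\subsection{Construction of the bypass}

\begin{proof}[Proof of Proposition \ref{enneper}]
\textbf{Step 1: the scales.}
Put $Q_{j,s}(z)=Q_j(sz)/(3\la_js^2)$. By (b) and (c), $Q_{j,\la_j}\to z^2$. So $Q_j'$ has one zero $z_{j,0}=o(\la_j)$. The least modulus $\mu_j$ of its other zeros $z_{j,k}$ satisfies $\mu_j/\la_j\to\infty$ and $\mu_j\to0$. Moreover
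$$Q_{j,s}'(z)=(2+o(1))\,(z-z_{j,0}/s)\prod_{k\geq1}(1-sz/z_{j,k}).$$
Put $c^\pm=(\pm1,0)$. By \eqref{F2} we can fix a small $\vartheta>0$ such that, for large $j$,
\begin{equation}\label{valleys}
\re F_{Q_{j,s}}(c^\pm)\leq-\tfrac19\qquad\text{for }\la_j\leq s\leq\vartheta\mu_j.
\end{equation}
Along a subsequence, $Q_{j,\vartheta\mu_j}$ converges to a polynomial $Q_*$ of degree at least $3$. By (c) its degree is not divisible by $3$. By Lemma \ref{connected}, there is a path $\Gamma$ from $c^-$ to $c^+$ in $\{\re F_{Q_*}<0\}$. We fix $\Gamma$, and then take $R$ large depending on $\Gamma$ and $Q_*$.

By (b) and the inverse function theorem, the equation $z'^3-3\la_j^2\overline{z'}=w\circ\iota_j(z)$ has a solution on $2\la_j\leq|z|\leq\sqrt{\mu_j}$ with $|z'-z|/|z|+|d(z'-z)|\to0$. We cut off $z'-z$ between $|z|=2\la_j$ and $|z|=3\la_j$, and use the result as the new coordinate $z$.

For $\la_j\leq s\leq\vartheta\mu_j$, dilate the domain by $1/s$ and the target by $1/s^3$, and put $\sigma=\la_j/s\leq1$. The dilated metrics converge to the Euclidean metric. The dilated map $\iota_{j,s}$ has vertical component $3\sigma T_{j,s}$, where
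$$T_{j,s}-\re Q_{j,s}\to0\quad\text{in }C^1_{loc},\text{ uniformly in }s.$$
Its horizontal component is $z^3-3\sigma^2\bar z$ on bounded subsets of $\{|z|\geq4\sigma\}$. If $\sigma$ has a positive limit, then $\iota_{j,s}$ converges smoothly to the Enneper surface $(z^3-3\sigma^2\bar z,\ 3\sigma\re z^2)$, with $\sigma$ equal to that limit.

\medskip
\textbf{Step 2: the comparison maps.}
With $Q=Q_{j,s}$, define
$$f_{j,s,c}=\Big(P_c-3\sigma^2\overline{g_c}\,,\ 3\sigma\big[H_{Q,c}+\chi\cdot(T_{j,s}-\re Q)\circ g_c\big]\Big).$$
Where $\chi=1$ this equals $\iota_{j,s}\circ g_c$. So $f_{j,s,c}\circ g_c^{-1}$ is a smooth modification of $\iota_{j,s}$ inside $g_c(D_R)$, and it depends continuously on $(s,c)$. Let $e(j,s,c)$ be the resulting change of area, in the dilated metric.

Consider a sequence $(j,s,c)$ with $j\to\infty$, along which $\sigma$, $c$ and $Q_{j,s}$ converge. Denote the limits again by $\sigma$, $c$ and $Q$. We claim that
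\begin{equation}\label{gain}
\limsup\ (s/\la_j)^2e(j,s,c)\leq9\pi\re F_Q(c)+C|c|^2R^{-2}.
\end{equation}

Suppose first that $\sigma>0$. Then $Q=z^2$, and the maps converge to $(P_c-3\sigma^2\overline{g_c},3\sigma H_{Q,c})$ in Euclidean space. Since area is at most energy, any map $(w,y)$ satisfies
$$\Area-\int\Jac w\leq\int\Big(2|w_{\bar\zeta}|^2+\frac12|\nabla y|^2\Big),$$
with equality for the conformal Enneper map. The integral of $\Jac w$ depends only on the boundary values. Also $\int_{D_R}|\partial_\zeta g_c|^2=|g_c(D_R)|+\int_{D_R}|\partial_{\bar\zeta}g_c|^2$. So the limit of $e$ is at most
$$18\sigma^4\int_{D_R}|\partial_{\bar\zeta}g_c|^2+\frac{9\sigma^2}2\Big(\int_{D_R}|\nabla H_{Q,c}|^2-\int_{g_c(D_R)}|\nabla\re Q|^2\Big).$$
The first integral is $O(|c|^2R^{-2})$, and Lemma \ref{energy} gives \eqref{gain}.

Suppose next that $\sigma\to0$. Let $\omega$ be the contraction of the volume form of the dilated metric with $\nabla y/|\nabla y|$. By (a), $\omega$ is closed. So we may compute $e$ with the area density replaced by the non-negative \emph{excess density} $|\xi|-\omega(\xi)$, where $\xi=\partial_1f\wedge\partial_2f$.

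For $f=(w,y)$, the bivector $\xi$ is $\Jac w$ times the horizontal coordinate bivector, which is tangent to the leaves, plus a term $\xi'$ with $|\xi'|\leq C|\nabla w||\nabla y|$. Where $|w_{\bar\zeta}|<\frac12|w_\zeta|$, the excess density is at most $C|\xi'|^2/\Jac w\leq C|\nabla y|^2$. Elsewhere it is at most $2|\xi|\leq C(|w_{\bar\zeta}|^2+|\nabla y|^2)$. For $f_{j,s,c}$ it is therefore at most $C\sigma^2$ on $D_R$. After division by $\sigma^2$, it converges to $\frac92|\nabla H_{Q,c}|^2$ wherever $P_c'\neq0$. In the same way, the excess density of $\iota_{j,s}$, divided by $\sigma^2$, converges to $\frac92|\nabla\re Q|^2$ for $z\neq0$. We apply dominated convergence to the first map and Fatou's lemma to the second. Then Lemma \ref{energy} gives \eqref{gain} again.

\medskip
\textbf{Step 3: the path.}
Keep $c=c^-$ and increase $s$ from $\la_j$ to $\vartheta\mu_j$. Then move $c$ along $\Gamma$. Finally keep $c=c^+$ and decrease $s$ back to $\la_j$. By \eqref{valleys}, \eqref{gain} and compactness, if $R$ is large and then $j$ is large, all the corresponding modifications of $\iota_j$ have smaller area than $\iota_j$. They take place in balls which shrink to $q$, so they are of the form $\exp_{\iota_j}\xi$.

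It remains to join the ends of this path to a negative direction. At $s=\la_j$, consider the compactly supported variations
$$v_{j,\theta}=f_{j,\la_j,(\theta,0)}\circ g_{(\theta,0)}^{-1}+\big(\iota_{j,\la_j}-f_{j,\la_j,0}\big),\qquad\theta\in[-1,1].$$
We have $v_{j,0}=\iota_{j,\la_j}$, and the term in parentheses tends smoothly to zero. So these families converge smoothly to a variation of the Enneper surface. By \eqref{F2} and \eqref{gain}, the area change of the limit variation is at most $-\pi\theta^2$.

Near $\theta=0$ the maps are immersions, so their areas converge in $C^2$ as functions of $\theta$. The first derivative at $0$ vanishes for each $j$, by minimality. Hence, for large $j$, the velocity of $v_{j,\theta}$ at $0$ is a negative direction, and $v_{j,\theta}$ has smaller area than $v_{j,0}$ for $0<|\theta|\leq1$. At $\theta=\pm1$ the term in parentheses can be removed by a linear homotopy which preserves this inequality. This completes the bypass.
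\end{proof}

\subsection{Proof of Theorem \ref{limit}}

Degenerations of immersed surfaces of bounded index are described in general by Meeks and P\'erez \cite{MP}. The case we need has a short direct proof.

If the curvature of $\tilde S_j$ is bounded along a subsequence, then $V$ is regular. So assume that $\Lambda_j=\max|A|\to\infty$. Let the maximum be attained at $x_j\in\tilde S_j$, with image $q_j\to q$. By \S\ref{known}.$3^\circ$ and Proposition \ref{essential}, for large $j$ the surface $\tilde S_j$ has index one and has no bypass. Its dilations by $\Lambda_j$, based at $x_j$, subconverge to a catenoid or an Enneper surface. A compact piece of this limit is unstable, so the complement of the corresponding piece of $\tilde S_j$ is stable. With $\varrho=\dist(\cdot,q_j)$, it follows that $|A|\leq C/\varrho$ on $\tilde S_j$.

Fix a small $\ep>0$. We claim that there are $R$ and $r$ such that $\varrho|A|\leq\ep$ on $\{R/\Lambda_j\leq\varrho\leq r\}$ for large $j$. Otherwise this fails at scales $s_j\to0$ with $s_j\Lambda_j\to\infty$. In a ball the surfaces are two-sided and have quadratic area growth. The stability inequality, with a logarithmic cutoff on both sides of the scale $s_j$, shows that $\int|A|^2\to0$ over $\{s_j/2<\varrho<2s_j\}$. Elliptic estimates then give a contradiction.

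For large $R$ and small $r$, the intrinsic Hessian of $\varrho^2$ is at least $2-3\ep$ on this region. The component of $\{\varrho\leq R/\Lambda_j\}$ through $x_j$ is close to a large piece of the model surface, so $|\nabla\varrho|^2\geq1-2\ep$ on its boundary. By the Hessian bound, this inequality persists along the gradient lines of $\varrho$. Hence the component $\Delta_j$ of $\{\varrho<r\}$ through $x_j$ is obtained from that piece by attaching collars. After scaling, each level curve of $\varrho$ in a collar is close to a multiply covered great circle. The multiplicity is constant along the collar. It is $1$ on each of the two collars of a catenoid, and $3$ on the single collar of an Enneper surface.

The other components have bounded curvature near $q$, by \S\ref{known}.$3^\circ$. So we need only show that the limit of $\Delta_j$ is regular at $q$. In the catenoid case, each collar converges to a punctured minimal disk of density one at $q$. It is smooth across $q$ by Allard's theorem.

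In the Enneper case, $\Delta_j$ is a disk of small area. Parametrize it conformally by a map $\iota_j$ of the unit disk, with $0$ corresponding to $x_j$. By the small energy estimate, $\iota_j$ subconverges smoothly on compact sets to a conformal harmonic map $\iota$. The annuli $\{r/2<\varrho<r\}$ in $\Delta_j$ have modulus bounded below, so the sets $\{\varrho\leq r/2\}$ stay in a compact part of the unit disk. Thus $\iota$ parametrizes the limit near $q$. All the sublevel sets of $\varrho$ bounded by curves in the collar are connected, so $\iota^{-1}(q)=\{0\}$. The density at $q$ is three, so $0$ is a branch point of order two. If it were true, Proposition \ref{enneper} would give a bypass on $\tilde S_j$. So it is false, and $V$ is regular. \qed

\section{Convergence results}\label{convergence}

\subsection{Descent away from a compact set of regular varifolds}

Fix generic metrics $h_j\to h$. Let $\G$ be the union of the following two sets:
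\begin{itemize}
\item the subsequential limits of $h_j$-essential varifolds of mass at most $2\W$;
\item the regular varifolds of mass at most $2\W$ with $|A|\leq C_0$, including the zero varifold.
\end{itemize}
Then $\G$ is compact, and by Theorem \ref{limit} all its elements are regular. Put $\dd(u)=d_V(|u|,\G)$.

\begin{lemma}\label{descent}
There is a positive non-decreasing function $\delta$ on $(0,\infty)$ such that the following holds for each $\ep>0$ and all sufficiently large $j$. Suppose that $\Area_j(u)\leq2\W$, $\dd(u)\geq\ep$ and $L>\Area_j(u)$. Then there is a path from $u$, with $\Area_j<L$, which stays within varifold distance $\dd(u)/2$ of $|u|$ and ends with
$$\Area_j\leq\Area_j(u)-\delta(\dd(u)).$$
\end{lemma}

\begin{proof}
It suffices to find a constant $\delta$ for each dyadic range of $\dd(u)$, since only finitely many such ranges occur above $\ep$. Suppose that this fails for one range. Along a subsequence we obtain $|u_j|\to V\notin\G$, numbers $L_j>\Area_j(u_j)$, and $\eta>0$, with the following property. Every path from $u_j$ which has $\Area_j<L_j$ and stays within distance $2\eta$ of $V$ has $\Area_j\geq L_j-o(1)$, uniformly.

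Let $v_j$ be ends of such paths, with $|v_j|\to V'$ and $d_V(V',V)\leq\eta$. Using short flows we see that $V'$ is stationary. So it has small mass in small balls. An $O$-deformation of $v_j$ with $\Area_j<L_j$ moves the varifold by at most $2\|V'\|(\overline O)+o(1)$. Hence $v_j$ is almost minimizing in all sufficiently small balls, and $V'$ is regular by Theorem \ref{am}. In particular $V$ is regular.

Now let $B$ be any ball of radius $3r_0$. Suppose that, for infinitely many $j$, some $B$-deformation of $u_j$ with $\Area_j<L_j$ reaches distance $\eta$ from $V$. Stopping it at the first such time, we get in the limit a regular $V'\neq V$ which equals $V$ outside $\overline B$. This contradicts (U). So $u_j$ is almost minimizing in $B$. By Theorem \ref{am}, $|A|\leq C_0$ on $V$. Thus $V\in\G$, a contradiction.
\end{proof}

\subsection{Proof of Theorems \ref{main2} and \ref{main}}

Fix $\ep\in(0,\W)$ and put $L=\W+\ep$. Choose $\gamma\in[\beta]$ with area less than $\W+\ep/2$. Take $j$ so large that $\Area_j<L$ along $\gamma$, that Lemma \ref{descent} applies, and that every $h_j$-essential varifold of mass at most $2\W$ lies within $\ep/2$ of $\G$.

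Call $u$ \emph{allowed} if $\Area_j(u)<L$ and
\begin{equation}\label{allowed}
\dd(u)>2\ep\quad\Longrightarrow\quad\Area_j(u)<L-\delta(\dd(u)/3).
\end{equation}
Call a path \emph{obstructed} if $\Area_j<L$ along it, $\dd\leq\ep$ at its ends, and it is not homotopic to a path of allowed maps. We show that no path is obstructed.

\medskip
\textbf{Step 1: cutting.}
Every obstructed path has an obstructed subpath on which $\dd\geq\ep$, with equality at the ends. Indeed, consider the finitely many components of $\{\dd>\ep\}$ on which $\dd$ reaches $2\ep$. The rest of the path is allowed, so one of these arcs is obstructed.

\medskip
\textbf{Step 2: descending.}
Let $\dd(u)=\ep$ and $\Area_j(u)<L'\leq L$. We claim that there is a path of allowed maps from $u$, with $\Area_j<L'$, whose end has $\dd<\ep$ and $\Area_j<L'-\delta(\ep)$.

Put $u_0=u$. Apply Lemma \ref{descent} repeatedly to obtain $u_1,u_2,\dots$, until $\dd(u_k)<\ep$. Each step gains at least $\delta(\ep)$, so the process stops. In the first step we use the bound $L'$, and $\dd\leq\frac32\ep$ along it. In the step starting at $u_k$, for $k\geq1$, we use the bound $L'-\delta(\dd(u_{k-1}))$, and $\dd\leq\frac94\dd(u_{k-1})$ along it. So all these maps are allowed.

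\medskip
\textbf{Step 3: min-max over the obstructed paths.}
Suppose that obstructed paths exist, and let $\ell<L$ be the infimum of their maximal $h_j$-areas. Given $L'\in(\ell,L]$, take one with $\Area_j<L'$. Cut it by Step 1, and prolong both ends by Step 2. The result is obstructed and has $\Area_j<L'$, and its ends have area less than $L'-\delta(\ep)$.

Let $\Pi$ be the family of paths homotopic to an obstructed path whose ends have area at most $\ell-\delta(\ep)/2$. We have just shown that its min-max value is $\ell$. By Lemma \ref{carrier} for the metric $h_j$, $\Pi$ contains a path with $\Area_j<L$ such that $\dd<\ep$ wherever $\Area_j\geq\ell$. This path is obstructed. Its subpath from Step 1 is obstructed and has maximal area less than $\ell$. This contradicts the definition of $\ell$.

\medskip
\textbf{Step 4: conclusion.}
The ends of $\gamma$ have $\dd=0$. So $\gamma$ is homotopic to a path of allowed maps. Letting $\ep\to0$ and $j\to\infty$, we obtain $\gamma_n\in[\beta]$ whose maximal $h$-area tends to $\W$. The function $\delta$ does not depend on $\ep$ or $j$. So \eqref{allowed} shows that
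$$\Area(\gamma_n(t_n))\to\W\quad\Longrightarrow\quad\dd(\gamma_n(t_n))\to0.$$
Apply Theorem \ref{tight} to $\gamma_n$ in the metric $h$. Every sequence $\rho_n(t_n)$ with area tending to $\W$ has a bubble convergent subsequence, and the varifold of the limit lies in $\G$. It is therefore regular. By \S\ref{known}.$1^\circ$, this proves Theorem \ref{main2}.

Each non-constant component of such a limit is a branched covering, of some degree $m$, of a closed oriented immersed surface. If that surface is a sphere, we replace the component by $m$ copies of it. Otherwise we replace it by a connected unbranched covering of degree $m$. The varifold does not change, and by the Riemann-Hurwitz formula the total genus does not increase. So every limit is the varifold of an immersion as in Theorem \ref{main}. That theorem now follows by contradiction from Theorem \ref{main2}. \qed

\subsection{Proof of Theorem \ref{example}}\label{higher}

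\textbf{Step 1: the manifold.}
Consider the smooth complex surface with boundary
$$X=\big\{(s,[x:y:z])\in\C\times\C P^2:\ \tfrac12\leq|s|\leq2,\ \ y^2z=x^3+(s-1)z^3\big\}.$$
Its fibers $C_s$ are smooth cubics, except for the cuspidal cubic $C_1$. Scale the Fubini-Study metric $g_{FS}$ and its form $\omega$ so that cubics have area one. The divisor $\{z=0\}$ of $X$ is three times a section, so $\omega$ has integer periods on $X$. Put $g_X=|ds/s|^2+g_{FS}$, $\theta=\arg s$, and $Y=\{|s|=1\}$.

Let $N_1$ be the product of the double of $X$ with $T^{k-4}$, and regard $X$ as a subset of $N_1$. Smoothing the folding map gives a smooth map $\Phi:N_1\to X$ which is the projection near $Y$. Choose a metric $h\geq\Phi^*g_X$, with equality on $TX$ along $Y$, and with $h-\Phi^*g_X$ positive definite off $Y$. Pull back $\omega$ and $\theta$ by $\Phi$. By Wirtinger's inequality, every oriented unit $2$-plane $\xi$ satisfies
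\begin{equation}\label{calib}
\omega(\xi)^2+\big|d\theta|_\xi\big|^2\leq1,\quad\text{with strict inequality off }Y.
\end{equation}
Let $N$ be the cyclic cover of large degree $m$ on which $\theta$ takes values in $\R/2\pi m\Z$. We keep the same names for the lifted objects.

\medskip
\textbf{Step 2: the sweep-out.}
The fibers in $Y$ have parametrizations by a torus, of area one, which are continuous and periodic in $\theta$. To see this, map the curve $y^2=x^3+1$ by $(x,y)\mapsto(a^2x,a^3y)$, where $a^6=s-1$. As $a\to0$, precompose with the radial map $r\mapsto\min(r,|a|r/(r_1-r))$ of a small flat disk $\{r<r_1\}$ about the point at infinity. The maps then converge in $C^0\cap W^{1,2}$ to a parametrization of $C_1$ which is constant off this disk. The two one-sided limits are joined by rotating the disk.

View a surface of genus three as two oppositely oriented tori joined by two tubes. Map both tori to a smooth fiber, one tube to a point, and the other tube to a loop which goes once around the $\theta$-circle. Move one torus once around this circle, so that the first tube becomes a loop and the second becomes a point. At the start and at the end, open the tube which is mapped to a point, retracting both punctured tori onto a graph. This is a sweep-out $\beta$ with area at most $2$ which sweeps out the cycle $Y$. For $g>3$, we collapse the extra handles. Thus $\W\leq2$.

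\medskip
\textbf{Step 3: the lower bound.}
Let $\rho\in[\beta]$. Its slices define integral cycles $T_t$ which are continuous in the flat norm. By Almgren's construction \cite{Alm} (see also \cite{CZ}), $T_t=\partial R_t$ for a continuous family of integral currents, with $R_0=0$ and $R_1$ homologous to $Y$. Let $f_t(\theta)$ be the integral of $\omega$ over the slice of $R_t$ at $\theta$. Let $l_t(\theta)$ be the mass of the slice of $T_t$. With a suitable orientation, the mean of $f_t$ moves continuously from $0$ to $1$. Choose an interval of times on which it goes from $\frac14$ to $\frac34$ and stays between these values.

The isoperimetric inequality in $N_1$ and the integrality of the periods give $\dist(f_t,\Z)\leq Cl_t^2$, with $C$ independent of $m$. Since $\omega$ is closed, the derivative of $f_t$ is, up to sign, the push-forward by $\theta$ of $\omega$ restricted to $T_t$. So \eqref{calib} gives
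$$\Area(\rho(t))^2\geq(\operatorname{Var}f_t)^2+\Big(\int l_t\Big)^2,$$
where $\operatorname{Var}$ is the total variation.

Let $t$ lie in the chosen interval, with $\Area(\rho(t))\leq3$. Then $|f_t|\leq4$, and $f_t$ is within $C/m$ of an integer off a set of measure at most $3\sqrt m$. So the sets $\{f_t\leq C/m\}$ and $\{f_t\geq1-C/m\}$ both have measure at least $cm$. Put $a_0=(\inf f_t)_+$ and $a_1=(1-\sup f_t)_+$. Then
$$\int l_t\geq cm(\sqrt{a_0}+\sqrt{a_1}),\qquad\operatorname{Var}f_t\geq2(1-a_0-a_1).$$
Fixing $m$ large, we obtain
$$\Area(\rho(t))^2\geq4+\frac12\Big(\int l_t\Big)^2.$$
Hence $\W=2$.

\medskip
\textbf{Step 4: the singular limit.}
Along a minimizing sequence, $\int l_t\to0$ and the area tends to $2$, uniformly on the chosen intervals. So $f_t$ is uniformly $L^1$-close to an integer valued function of variation at most $2$ and mean in $[\frac14,\frac34]$. Such a function is the indicator function of an arc. The ends of this arc move continuously up to errors tending to zero, while its length changes by about $\pi m$. So at some times $t_n$, one end tends to a point of $2\pi\Z$, along a subsequence.

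Let $V$ be a limit of $|\rho_n(t_n)|$. It has mass $2$, and the integral of $|\omega|$ against $V$ is at least one over each end of the limit arc. By \eqref{calib}, $V$ is supported in the two corresponding fibers of $Y$, with mass one on each. One of them is a cuspidal cubic. If $V$ were induced by a minimal immersion, then by unique continuation this whole cubic would be locally a finite union of smooth disks. That fails at the cusp. \qed

\end{document}
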